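\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hi}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\di}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\xo}{\langle x_1\rangle}
\newcommand{\tL}{\widetilde\Lambda}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Charge transport at finite voltage in a mobility gap]{Adiabatic charge
transport at finite voltage and the Kubo formula in a mobility gap}
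\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random Landau Hamiltonian at zero temperature is driven by a potential step of
height $\beta g(\eps t)$. The Fermi energy lies in the region of dynamical
localization. We show that, almost surely, the Hall charge transported up to time
$1/\eps$ equals the Kubo-St\v{r}eda conductance times the time integral of the
voltage, with an error $O(|\beta|\log^p(1/\eps))$. No relation between $\eps$ and
$\beta$ is required. Hence the adiabatic and the weak field limits commute, and the
adiabatic response is exactly linear at small finite voltage. The proof combines a
static form of Ohm's law, a gapless bound on the absorbed energy, and local gaps
produced by the disorder.
\end{abstract}

\maketitle

\section{Introduction}

The precision of the integer quantum Hall effect is usually explained by computing
the conductance in first order perturbation theory and identifying the result with a
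topological invariant \cite{BES}. The experiment, however, is done at a finite
voltage which varies extremely slowly, and with the Fermi energy inside a band of
localized states. We prove, for the random Landau model of non-interacting
electrons, that the first order answer is exact under these conditions.

The unperturbed Hamiltonian acts on $L^2(\R^2)$ as
\[
H=\mathbf p_B^2+V,\qquad
\mathbf p_B=\bigl(p_1-\tfrac B2x_2,\;p_2+\tfrac B2x_1\bigr),
\]
where $V$ is a smooth random potential of Anderson type, not necessarily weak. A
voltage $v(t)$ is applied across the line $x_1=0$:
\begin{equation}\label{eq:Ht}
H(t)=H+v(t)\Lambda_1,\qquad v(t)=\beta g(\eps t),\qquad 0\le t\le 1/\eps .
\end{equation}
Here $\Lambda_j$ is a smooth unit step in the variable $x_j$. Let $\varrho(t)$ be the
state that evolves from the Fermi projection $P=\1(H\le E_F)$. The excess current
through the line $x_2=0$ and the Kubo-St\v{r}eda conductance are
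\begin{gather}
\J(t)=\Tr\,(\varrho(t)-P)J,\qquad J=\im[H,\Lambda_2],\label{eq:J}\\
\sigma=\im\Tr P\bigl[[P,\Lambda_1],[P,\Lambda_2]\bigr].\label{eq:sigma}
\end{gather}
Linear response theory obtains $\J=\sigma v$ by sending first $\beta$ and then $\eps$
to zero. The physical order is the opposite one; compare van Kampen's objection
\cite{VK}. Our main result is the estimate
\begin{equation}\label{eq:intro}
\int_0^t\J(s)\,\di s=\sigma\int_0^tv(s)\,\di s+O\bigl(|\beta|\log^p(\e/\eps)\bigr),
\end{equation}
valid for $E_F$ in a mobility gap, for all $\eps\le1$, and for all $|\beta|$ below a
fixed threshold. The main term is of size $\beta/\eps$, so the order of the limits is
irrelevant. In fact the limit $\beta\to0$ is not needed at all.

When $E_F$ lies in a spectral gap the problem is well understood. Avron, Seiler and
Yaffe \cite{ASY} treated finite systems. Elgart and Schlein \cite{ES}, whose setting
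we adopt with the opposite orientation of the current, proved
$\J=\sigma v+O(\tau^{-2})$ for Landau type Hamiltonians and $\beta=\eps=1/\tau$. The
absence of power law corrections in gapped systems is shown in \cite{KS,BDFL,MM}.
A spectral gap, however, does not account for the plateaus.

Much less is known in a mobility gap. The unphysical order of limits was treated,
for the conductivity, by Bouclet, Germinet, Klein and Schenker \cite{BGKS}. For
$\beta=\eps$, Nakano and Kaminaga \cite{NK} proved absence of transport when the whole
spectrum is localized; a preprint on the Hall current in this regime \cite{AES} was
withdrawn. The closest result is due to De Roeck, Elgart and Fraas \cite{DEF}. They
formulate the problem of linear response as the existence of the joint limit
$\eps\ll\beta\to0$ of the time averaged conductance. For lattice models obeying a
fractional moment condition they prove convergence in mean along the curve
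$\eps=\exp(-\beta^{-a})$, for some $a>0$, and they remark that the two iterated limits
are not expected to agree. Estimate \eqref{eq:intro} solves this problem for the
continuum Landau model. It imposes no constraint linking $\eps$ to $\beta$, it holds
almost surely as well as in mean, and it shows that the iterated limits do agree.

The difficulty at fixed $\beta$ is that the Fermi level is crossed by eigenvalues, and
localized states hybridize over arbitrarily long distances \cite{KNS,DEF}. We make no
attempt to follow these states. We show instead that, whatever their occupation, the
current they carry is a time derivative up to a very small error. As in \cite{DEF},
local spectral gaps play a central role. We use them to build barriers for the current,
and we need no local adiabatic theorem.

Section \ref{sec:main} contains the theorem. In Section \ref{sec:dec} we state six
propositions and deduce the theorem from them. The trace estimates are proved in
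Section \ref{sec:tr}, the dynamical bounds in Section \ref{sec:prop}, and the
localization bounds in Section \ref{sec:loc}.

\section{Statement of the main result}\label{sec:main}

Let $C_b^\infty$ denote the smooth functions that are bounded together with all their
derivatives. The potential is
\begin{equation}\label{eq:V}
V(x)=V_0(x)+\sum_{j\in\Z^2}\omega_j\,u(x-j),
\end{equation}
where $V_0\in C_b^\infty$ is real and $0\le u\in C_c^\infty$, $u\not\equiv0$. The
$\omega_j$ are independent, take values in a common bounded interval, and have
uniformly bounded densities. The profile $g\in C^\infty(\R)$ is real and vanishes on
$(-\infty,0]$. For $x\in\Z^2$, $\chi_x$ is the indicator of the unit cell centered
at $x$.

\begin{defn}
A \emph{switch function} $\Lambda_j$, $j=1,2$, is a smooth function of $x_j$ alone with
values in $[0,1]$, equal to $0$ for $x_j\le-m$ and to $1$ for $x_j\ge m$, for some $m>0$.
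\end{defn}

\begin{defn}\label{def:mg}
The energy $E_F$ lies in a \emph{mobility gap} if there is $F\in C_c^\infty(\R)$, equal
to one near $E_F$, such that for every $N$ and all $x,y\in\Z^2$
\begin{equation}\label{eq:DL}
\E\,\sup_{s\in\R}\|\chi_x\e^{-\im sH}F(H)\chi_y\|\le C_N\langle x-y\rangle^{-N}.
\end{equation}
\end{defn}

\begin{thm}\label{thm}
Let $V$ be as in \eqref{eq:V}, let $E_F$ lie in a mobility gap, and let $\varrho$ solve
$\im\dot\varrho=[H(t),\varrho]$, $\varrho(0)=P$. There are $\beta_0>0$, $p<\infty$ and a
random variable $C_\omega$ with $\E\,C_\omega<\infty$ such that, almost surely,
statements (1)--(3) hold simultaneously for all $|\beta|\le\beta_0$, $0<\eps\le1$ and
$0\le t\le1/\eps$.
\begin{enumerate}
\item{}[Well-posedness] The operators in \eqref{eq:J} and \eqref{eq:sigma} are trace
class.
\item{}[Transported charge]
\begin{equation}\label{eq:charge}
\Bigl|\int_0^t\J(s)\,\di s-\sigma\int_0^tv(s)\,\di s\Bigr|
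\le C_\omega|\beta|\log^p(\e/\eps).
\end{equation}
\item{}[Instantaneous current]
\begin{equation}\label{eq:current}
|\J(t)-\sigma v(t)|\le C_\omega|\beta|\,(|\beta|+\eps)\log^p(\e/\eps).
\end{equation}
\item{}[Spectral gap] If instead $V$ is any real function in $C_b^\infty$ and
$E_F\notin\spec H$, then for some $\beta_0>0$ and the same range of parameters, (1)
holds and $|\J(t)-\sigma v(t)|\le C|\beta|\eps$.
\end{enumerate}
\end{thm}

\noindent{\it Remarks}
\begin{enumerate}
\item Let $g=1$ on $[\frac12,1]$ and define the measured conductance, as in
\cite{DEF}, by
$\sigma_{\rm m}(\beta,\eps)=2\eps\beta^{-1}\int_{1/(2\eps)}^{1/\eps}\J(t)\,\di t$. Then
\eqref{eq:charge} gives
\[
\sup_{0<|\beta|\le\beta_0}|\sigma_{\rm m}(\beta,\eps)-\sigma|
\le4C_\omega\,\eps\log^p(\e/\eps).
\]
In particular $\lim_{\eps\to0}\sigma_{\rm m}(\beta,\eps)=\sigma$ for every fixed
$0<|\beta|\le\beta_0$.
\item Condition \eqref{eq:DL} concerns only the unperturbed operator. It holds
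throughout the region where multiscale analysis applies \cite{GK1,GK2}. For the Landau
model see \cite{CH,Wa,GKS}: for suitable $u$, suitable disorder and large $B$, this
region includes all of a given Landau band except energies within $O(B^{-1}\log B)$ of
its center. In the ergodic case $2\pi\sigma$ is a nonrandom integer, constant on each
interval of localization \cite{GKS,GKS2}.
\item For $\beta=\eps=1/\tau$, part (4) is the bound of \cite{ES} for smooth data, and
part (3) extends it to a mobility gap with the error $\tau^{-2}\log^p\tau$. More
generally, $\J(t)/\beta-\sigma g(\eps t)\to0$ without any time average as
$\beta,\eps\to0$ with $\eps\ge\exp(-|\beta|^{-a})$, for any $a<1/p$.
\item We do not determine the best power $p$. The heuristic picture of \cite{KNS}
suggests that some logarithm is present in \eqref{eq:charge}. We also make no claim
that the instantaneous current converges as $\eps\to0$ at fixed $\beta$ in a mobility
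gap.
\end{enumerate}

We use the following conventions. Constants $C,c,C_N$ depend on the model, $E_F$, $g$
and the switch functions, but not on $\omega,\beta,\eps,t$ or the position. The symbol
$w(r)$ stands for a function $C\e^{-cr^\zeta}$ with $c,\zeta>0$, which may change from
line to line. We write $|x|$ for the maximum norm, $\chi_x^+$ for the indicator of the
$3\times3$ block of cells around $x$, and $\|\cdot\|_1,\|\cdot\|_2$ for the trace and
Hilbert-Schmidt norms. After a shift of the energy we may assume $V\ge2$. Then
$H_v:=H+v\Lambda_1\ge1$ for $|v|\le1$.

Let $\Hi^k$ be the domain of $(\mathbf p_B^2+1)^{k/2}$ and $\Hi^{-k}$ its dual. A
\emph{differential operator} is a polynomial in $\mathbf p_B$ with coefficients in
$C_b^\infty$. It is standard that such an operator, of order $j$, maps $\Hi^{k+j}$ to
$\Hi^k$, and that the norm of $\Hi^k$ is equivalent to $\|H_v^{k/2}\cdot\|$, uniformly in
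$\omega$ and $v$; compare \cite[Proposition 1]{ES}. We denote by $\|T\|_{(k)}$ the norm
of $T:\Hi^{-k}\to\Hi^k$, and call $T$ \emph{regular} if $\|T\|_{(k)}\le C_k$ for all $k$.

\section{Decomposition of the current and the Kubo formula}\label{sec:dec}

Write $\varrho=\varrho(t)$, $h=H_{v(t)}$ and $X=\varrho-P$. The proof in \cite{ES} rests on
Nenciu's expansion \cite{Ne}, which requires differentiable spectral projections.
These are not available here. We compare $\varrho$ instead with a stationary state $\Pi$
of $h$ that carries exactly the current $\sigma v$. We never differentiate $\Pi$, so
its dependence on $v$ is immaterial. The difference $\varrho-\Pi$ turns out to live
near $E_F$ in energy and near the line $x_1=0$ in space. Its current can then be
integrated by parts in time.

We begin with deterministic bounds. A \emph{cutoff of scale} $\delta\in(0,1]$ is a real
function $f$ on $[0,\infty)$, constant on $[|E_F|+1,\infty)$, with
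$|f^{(n)}|\le C^{n+1}\delta^{-n}n!^2$ for all $n\ge0$.

\begin{prop}[Local bounds]\label{prop:local}
Let $|v|\le1$, and let $S,S'\subset\R^2$ be at distance $r\ge1$.
\begin{itemize}
\item[a)] For differential operators $D,D'$ there is $k$ such that
\[
\|\chi_xDTD'\|_1\le C\|T\|_{(k)}^{1/2}\|\chi_x^+T\|^{1/2}.
\]
\item[b)] If $G(a)=f(a^2)$ and all its derivatives are integrable on $\R$, then
$\|\1_Sf(H_v)\1_{S'}\|\le r^{-n}\|G^{(n+1)}\|_{L^1}$ for $n\ge1$.
\item[c)] If $f$ is a cutoff of scale $\delta$, then
$\|\partial_vf(H_v)\|_{(k)}\le C_k\delta^{-2}$ and
\[
\|\1_Sf(H_v)\1_{S'}\|+\|\1_S\,\partial_vf(H_v)\1_{S'}\|\le\delta^{-2}w(\delta r).
\]
If $\Lambda_1$ equals a constant $c_0$ within distance $r$ of $S$, the same bound holds
for $\|\1_S(f(H_v)-f(H+c_0v))\|$.
\end{itemize}
\end{prop}

The next proposition contains all that we need to know about the disorder. Part c)
says that, for a narrow window of energies and voltages, one of $L$ parallel segments
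is a barrier.

\begin{prop}[Localization in the presence of the step]\label{prop:loc}
There is $d\in(0,\frac14]$ such that, with $I=[E_F-3d,E_F+3d]$, the following bounds
hold.
\begin{itemize}
\item[a)] For $|v|\le d$ we have $\E\sup_T\|\chi_xT\chi_y\|\le w(|x-y|)$. The supremum is
over all contractions $T$ that commute with $H_v$ and satisfy $T=T\1_I(H_v)$.
\item[b)] $\E\|\chi_x\1(|H-E_F|\le\eta)\|\le C\eta\log^C(\e/\eta)$ for $0<\eta\le1$.
\item[c)] For an integer $L\ge2$ put $\delta=L^{-6}$ and
\[
S_n=\{x\in\Z^2:\ |x_1|\le L,\ |x_2-4nL|\le m+2\}.
\]
For every $E\in I$ and $|v_0|\le1$ there is a random index $n\in\{1,\dots,L\}$ such
that
\[
\E\max_{x\in S_n}\|\chi_x\1_{I\cap[E-\delta,E+\delta]}(H_v)\|\le w(L)
\quad\text{if }|v|\le d,\ |v-v_0|\le\delta .
\]
\end{itemize}
\end{prop}

The proof bounds the supremum in a) by a measurable function, and such suprema are
always to be replaced by this majorant. We now fix $\beta_0$ by
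\begin{equation}\label{eq:beta0}
\beta_0\bigl(1+\|g'\|_{L^1(0,1)}\bigr)=d/4,
\end{equation}
so that $|v(t)|\le d/4$. We also fix cutoffs $\ph_-,\ph_0,\ph_+$ of scale one with
$\ph_-^2+\ph_0^2+\ph_+^2=1$ and
\[
\ph_\pm(\lambda)=0\ \text{ if }\pm(\lambda-E_F)\le d,\qquad
\ph_\pm(\lambda)=1\ \text{ if }\pm(\lambda-E_F)\ge2d .
\]
When estimating near a site $x$, we put $\tL=\Lambda_1$ if $x_1<0$ and
$\tL=\Lambda_1-1$ if $x_1\ge0$. Thus $\tL$ vanishes within distance $|x_1|-m$ of $x$.
Replacing $\Lambda_1$ by $\tL$ in \eqref{eq:Ht} changes the propagator only by a phase.
Let $\mu_x=\sup_T\|\chi_xT\tL\|$, with $T$ as in Proposition \ref{prop:loc} a) for $v=0$.
Then
\begin{equation}\label{eq:mu}
\E\,\mu_x\le w(|x_1|).
\end{equation}

A random operator $T$ is called \emph{local} if it is bounded on each $\Hi^k$, uniformly
in $\omega$, and $\E\|\chi_xT\chi_y\|\le w(|x-y|)$. It is \emph{$j$-confined} if it is
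regular and $\E(\|\chi_xT\|+\|T\chi_x\|)\le C_N\langle x_j\rangle^{-N}$ for all $N$. These
two notions serve only to justify manipulations with traces, and in them the constants
may depend on $\eps$. Cutoffs of $H_v$ are local. So is $P$, because $P-\ph_-^2(H)$ is one
of the contractions in Proposition \ref{prop:loc} a).

\begin{prop}[Trace class estimates]\label{prop:tr}\leavevmode
\begin{itemize}
\item[a)] Multiplication on either side by a local or a differential operator preserves
$j$-confinement. If $T$ is regular and local, $[T,\Lambda_j]$ is $j$-confined.
\item[b)] If $T$ is $1$-confined and $T'$ is $2$-confined, or conversely, then
$\E\sum_x\|T\chi_x\|_1\|\chi_xT'\|<\infty$. Almost surely $TT'$ and $T'T$ are trace class
and have the same trace.
\item[c)] If $T$ is $1$-confined, then almost surely $TJ$ is trace class. If $T$ is also
$2$-confined, then almost surely $T$ is trace class.
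\end{itemize}
\end{prop}

The comparison state is filled up to $E_F$ on the left of the step and up to $E_F+v$ on
its right.

\begin{prop}[Static Ohm's law]\label{prop:static}
For every $|v|\le d/4$ there is a regular and local random orthogonal projection $\Pi$,
commuting with $H_v$, such that
\begin{equation}\label{eq:Pi}
\ph_+(H_v)\Pi=\ph_-(H_v)(1-\Pi)=0,\qquad \E\|\chi_x(\Pi-P)\|\le w(|x_1|),
\end{equation}
and almost surely $\Tr\,(\Pi-P)J=\sigma v$.
\end{prop}

We let $Y=\varrho-\Pi$, with $\Pi$ taken at $v=v(t)$. The following deterministic bound
uses neither a gap nor localization. It expresses that a slow drive cannot change the
energy of a particle by much more than the total variation of $v$.

\begin{prop}[Energy confinement]\label{prop:energy}
For $j=1,2$ and every $N$,
\[
\|\chi_x\ph_+^j(h)\varrho\|+\|\chi_x\ph_-^j(h)(1-\varrho)\|
\le|\beta|\eps\,w(|x_1|)+C_N\eps^N ,
\]
where $w$ does not depend on $N$.
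\end{prop}

\begin{prop}[Support and size of the excitation]\label{prop:X}\leavevmode
\begin{itemize}
\item[a)] $\varrho$ is regular, $\|X\|_{(k)}\le C_k|\beta|/\eps$, and for every $N$
\begin{equation}\label{eq:apriori}
\|\chi_xX\|\le C_N|\beta|\eps^{-2N-4}\bigl(\xo^{-N}+\mu_x\bigr).
\end{equation}
The first derivatives of $X/\beta$ with respect to the variables $\beta$, $\eps$ and
$s=\eps t$ have norm at most $C\eps^{-3}$.
\item[b)] There is $p_0$ such that, for every $N$,
\[
\E\bigl(\|\chi_xX\|+\|\chi_xY\|\bigr)\le C_N\eps^N\xo^{-N}
\quad\text{if }|x_1|\ge\log^{p_0}(\e/\eps).
\]
\item[c)] Let $2^{-\nu-1}\le\eps\le2^{-\nu}$ with an integer $\nu\ge0$, and put
\[
z_x=1+\sum_{j=0}^\nu2^j\|\chi_x\1(|H-E_F|\le2^{-j})\|.
\]
Then $\|\chi_xX\|\le C|\beta|z_x$ and $\|\chi_x\dot\varrho\|\le C|\beta|(|\beta|+\eps)z_x$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm}]
Part (1): By Proposition \ref{prop:tr}, the operator in \eqref{eq:sigma} is trace class
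and $\E|\sigma|<\infty$. Proposition \ref{prop:local} a) gives
\[
\|XJ\|_1\le\sum_{|x_2|\le m+1}\|\chi_xJX\|_1
\le C\sum_{|x_2|\le m+1}\|\chi_x^+X\|^{1/2}.
\]
By \eqref{eq:apriori} and \eqref{eq:mu} the sum converges on an event of full
probability that does not depend on $\beta,\eps,t$.

\smallskip
Parts (2) and (3): Fix $\nu\ge0$ and let $2^{-\nu-1}\le\eps\le2^{-\nu}$. In Steps 1--3 the
parameters $\beta,\eps,t$ are fixed. A random variable is \emph{negligible} if its
expected modulus is at most $C_N\eps^N$ for all $N$, uniformly in $\nu,\beta,\eps,t$. Let
$L=\lceil C_1(\nu+1)^{p_1}\rceil$ and $\delta=L^{-6}$. We take $C_1$ and $p_1$ so large that
$\delta\le d$, that $L\ge4\log^{p_0}(\e/\eps)+8$, and that $w(L)$ is negligible for the
finitely many functions $w$ evaluated at $L$ below.

\smallskip
\emph{Step 1: moving the fiducial line.} Choose $\xi$ supported in $[-1,1]$, with
$|\xi^{(n)}|\le C^{n+1}n!^2$ and $\sum_{k\in\Z}\xi(\cdot-k)^2=1$. The functions
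$f_k(\lambda)=\ph_0(\lambda)\xi(\lambda/\delta-k)$ are cutoffs of scale $\delta$. We keep only the
$O(1/\delta)$ nonzero ones; for these, $k\delta\in I$. Let $n(k,l)$ be the index of
Proposition \ref{prop:loc} c) for $E=k\delta$ and $v_0=l\delta$. For $|v|\le d/4$ define
\begin{gather*}
\Lambda^{(k)}=\sum_l\xi(v/\delta-l)^2\,\Lambda_2\bigl(x_2-4n(k,l)L\bigr),\qquad
J^{(k)}=\im[H,\Lambda^{(k)}],\\
A(v)=\Lambda_2-\ph_+\Lambda_2\ph_+-\ph_-\Lambda_2\ph_--\sum_kf_k\Lambda^{(k)}f_k ,
\end{gather*}
where the cutoffs are evaluated at $H_v$. Then
\begin{equation}\label{eq:Jdec}
J=\im[H_v,A]+\ph_+J\ph_++\ph_-J\ph_-+\sum_kf_kJ^{(k)}f_k .
\end{equation}
Since the squares of $\ph_\pm$ and the $f_k$ add up to one,
\[
A=\sum_{f\in\{\ph_\pm,f_k\}}f[f,\Lambda_2]+\sum_kf_k(\Lambda_2-\Lambda^{(k)})f_k .
\]
The operators $\ph_-$, $\ph_+-1$ and $f_k$ are regular, and $\Lambda_2-\Lambda^{(k)}$ is supported
in $|x_2|\le4L^2+m$. By Proposition \ref{prop:local} c), the self-adjoint operators $A$
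and $\partial_vA$ have $(k)$-norms at most $C_kL^C$, and
$\|\chi_xA\|+\|\chi_x\partial_vA\|\le L^Cw(\delta|x_2|)$. Thus $A$ is $2$-confined, and
Proposition \ref{prop:local} a) gives
\begin{equation}\label{eq:A}
\|A\chi_x\|_1+\|\partial_vA\,\chi_x\|_1\le L^Cw(\delta|x_2|).
\end{equation}

The operator $Y=X+(P-\Pi)$ is $1$-confined, and $\im[Y,h]=\dot\varrho$ because $\Pi$ commutes
with $h$. Propositions \ref{prop:tr} and \ref{prop:static} and \eqref{eq:Jdec} yield,
almost surely, the basic identity
\begin{equation}\label{eq:basic}
\J-\sigma v=\Tr YJ=\Tr\dot\varrho A+r,
\end{equation}
where
\begin{equation}\label{eq:r}
r=\Tr\ph_+\varrho\,\ph_+J-\Tr\ph_-(1-\varrho)\ph_-J+\sum_k\Tr f_kYf_kJ^{(k)} .
\end{equation}

\smallskip
\emph{Step 2: the remainder.} We claim that
\begin{equation}\label{eq:rbound}
|r|\le C|\beta|\eps+\text{negligible}.
\end{equation}
For $f\in\{\ph_\pm,f_k\}$ we have $\|\chi_xfY\|\le\sum_y\|\chi_xf\chi_y\|\|\chi_yY\|$. For
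$|y-x|\le|x_1|/2$ we use Proposition \ref{prop:X} b). For the other $y$ we use Proposition
\ref{prop:local} c) if $f=\ph_\pm$, and Proposition \ref{prop:loc} a) if $f=f_k$. This gives
\begin{equation}\label{eq:far}
\E\|\chi_xfY\|\le C_N\eps^N\xo^{-N}\qquad(|x_1|\ge L-1).
\end{equation}
The first two terms of \eqref{eq:r} have the form $\pm\Tr TT^*J$, with the regular
operator $T=\ph_\pm Y$. By Proposition \ref{prop:local} a),
\[
|\Tr TT^*J|\le\sum_{|x_2|\le m+1}\|\chi_xT\|_2\|\chi_xJT\|_2
\le C\sum_{|x_2|\le m+1}\|\chi_x^+T\| .
\]
The sites with $|x_1|<L$ contribute at most $C|\beta|\eps+C_NL\eps^N$ by Proposition
\ref{prop:energy}. The others give a negligible contribution by \eqref{eq:far}.

The operator $J^{(k)}$ is a convex combination of the currents through the lines
$x_2=4nL$, with $n=n(k,l)$ and $|v-l\delta|\le\delta$. By Proposition \ref{prop:local} a), each
of them contributes to \eqref{eq:r} at most
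\[
C\sum_{|x_2-4nL|\le m+1}\|\chi_x^+f_kYf_k\|^{1/2}.
\]
For $|x_1|<L$ the summands are negligible by Proposition \ref{prop:loc} c), since $f_k$ is
supported in $I\cap[k\delta-\delta,k\delta+\delta]$. For $|x_1|\ge L$ we sum over all $n\le L$ and use
\eqref{eq:far}. There are only $O(L^6)$ values of $k$, so \eqref{eq:rbound} follows.

\smallskip
\emph{Step 3: the main term.} With the right side of \eqref{eq:A} as a weight, put
\[
Z_\nu=1+L^C\sum_{|x_1|\le L}z_x\,w(\delta|x_2|).
\]
Proposition \ref{prop:loc} b) shows that $\E Z_\nu\le C(\nu+1)^{p_2}$ for some $p_2$. We apply
the inequality $|\Tr TA|\le\sum_x\|\chi_xT\|\|A\chi_x\|_1$, and its analogue for $\partial_vA$, to
$T=X$ and $T=\dot\varrho$. For $|x_1|\le L$ we use Proposition \ref{prop:X} c). For $|x_1|>L$ we
use Proposition \ref{prop:X} b) and
$\|\chi_x\dot\varrho\|=\|\chi_x[h,Y]\|\le C\|\chi_x^+Y\|^{1/2}$. The result is
\begin{align}
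|\Tr\dot\varrho A|&\le C|\beta|(|\beta|+\eps)Z_\nu+\text{negligible},\label{eq:m1}\\
|\Tr XA|+|\Tr X\partial_vA|&\le C|\beta|Z_\nu+\text{negligible}.\label{eq:m2}
\end{align}
Moreover, almost surely,
\begin{equation}\label{eq:parts}
\int_0^t\Tr\dot\varrho A\,\di t'=\Tr X(t)A(v(t))-\int_0^t\dot v\,\Tr X\partial_vA\,\di t' .
\end{equation}
Indeed, this holds with $\Tr\chi_x(\cdot)\chi_x$ in place of the trace. The sums over $x$
converge uniformly in time by \eqref{eq:apriori}, \eqref{eq:A} and the identity
$\im\dot\varrho=[h,X]+v[\Lambda_1,P]$.

For $\beta\neq0$ let $\mathbf a=(\beta,\eps,\eps t)$, and set
\[
\Phi(\mathbf a)=\frac{\J(t)-\sigma v(t)}{\beta},\qquad
\Psi(\mathbf a)=\frac1\beta\int_0^t(\J-\sigma v)\,\di t' .
\]
We have $t\le1/\eps$ and $\int_0^t|\dot v|\le C$. By Fubini's theorem, time integrals of
negligible terms are negligible. Hence \eqref{eq:basic}, \eqref{eq:rbound} and
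\eqref{eq:m1}--\eqref{eq:parts} give
\begin{equation}\label{eq:fixed}
|\Phi(\mathbf a)|\le C(|\beta|+\eps)Z_\nu+\frac{\mathcal N(\mathbf a)}{|\beta|},\qquad
|\Psi(\mathbf a)|\le CZ_\nu+\frac{\mathcal N(\mathbf a)}{|\beta|},
\end{equation}
with $\mathcal N(\mathbf a)\ge0$ negligible.

\smallskip
\emph{Step 4: uniformity in the parameters.} Let $T$ be the difference of the values of
$X/\beta$ at two points $\mathbf a,\mathbf a'$ with the same $\nu$. By Proposition
\ref{prop:X} a) with $N=8$, we have $\|T\|_{(k)}\le C_k2^\nu$ and
\[
\|\chi_xT\|\le C2^{20\nu}\min\bigl\{|\mathbf a-\mathbf a'|,\ \xo^{-8}+\mu_x\bigr\}.
\]
We bound the minimum by the geometric mean and argue as in Part (1). This gives
\[
|\Phi(\mathbf a)-\Phi(\mathbf a')|+|\Psi(\mathbf a)-\Psi(\mathbf a')|
\le K_\omega2^{C\nu}|\mathbf a-\mathbf a'|^{1/4},
\]
where $K_\omega=C|\sigma|+C\sum_{|x_2|\le m+2}(\xo^{-8}+\mu_x)^{1/4}$ is integrable.

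Take a grid of mesh $2^{-M(\nu+1)}$ in the parameter set, on which
$|\beta|\ge c\,2^{-M(\nu+1)}$. Fix $M$ so large that passing to the nearest grid point changes
$\Phi$ and $\Psi$ by at most $K_\omega2^{-\nu}$. Let $\mathcal N_\nu$ be the sum of
$\mathcal N(\mathbf a)/|\beta|$ over the grid. Then $\E\,\mathcal N_\nu\le C2^{-\nu}$. By
\eqref{eq:fixed}, almost surely and for all $\mathbf a$ belonging to this $\nu$,
\[
\frac{|\Phi(\mathbf a)|}{|\beta|+\eps}+|\Psi(\mathbf a)|
\le Z_\nu':=C\bigl(Z_\nu+K_\omega+2^\nu\mathcal N_\nu\bigr).
\]
Parts (2) and (3) follow with $p=p_2+2$ and $C_\omega=C\sum_{\nu\ge0}(\nu+1)^{-p}Z_\nu'$.

\smallskip
Part (4): Choose $d$ so that $I\cap\spec H_v=\emptyset$ for $|v|\le d$. Proposition
\ref{prop:loc} is then trivially true, and the preceding argument applies, because the
other propositions use the randomness only through it. Now $f_k(h)=0$, so
$Y=\ph_+^2\varrho-\ph_-^2(1-\varrho)$. The operator $A$ does not depend on $L$, and
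$\|[h,A]\chi_x\|_1\le w(|x_2|)$. Propositions \ref{prop:energy} and \ref{prop:X} b) give
\[
|\Tr\dot\varrho A|=|\Tr Y[h,A]|\le C|\beta|\eps+\text{negligible}.
\]
Using this in place of \eqref{eq:m1}, we obtain $|\Phi|\le C\eps$ from Step 4.
\end{proof}

\section{Local bounds and trace estimates}\label{sec:tr}

Here we prove Propositions \ref{prop:local}, \ref{prop:tr} and \ref{prop:static}.

\begin{proof}[Proof of Proposition \ref{prop:local}]
a) Let $\theta_x$ be the translate of a smooth function which equals one near the cell and
is supported in the surrounding block. The embedding of the third Sobolev space of a
square into $L^2$ is trace class. Hence $\chi_xD:\Hi^k\to L^2$ is trace class for large $k$,
uniformly in $x$ by magnetic translations. Since $\chi_xD=\chi_xD\theta_x$, interpolation
gives
\[
\|\chi_xDTD'\|_1\le C\|\theta_xT\|_{(k)}\le C\|\theta_xT\|_{(2k)}^{1/2}\|\theta_xT\|^{1/2}.
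\]

b), c) Following \cite{CGT} we write
\[
f(H_v)=\frac1{2\pi}\int\widehat G(s)\cos\bigl(s\sqrt{H_v}\bigr)\,\di s .
\]
The wave equation has propagation speed one. Thus, for $|s|<r$, the operator
$\1_S\cos(s\sqrt{H_v})$ annihilates functions supported in $S'$, and it depends only on the
potential within distance $r$ of $S$. The inequality
$|\widehat G(s)|\le|s|^{-n-1}\|G^{(n+1)}\|_{L^1}$ proves b).

In c) we may subtract the value of $f$ at infinity. Then $G$ has compact support and
$|G^{(n)}|\le C^{n+1}\delta^{-n}n!^2$, so $|\widehat G(s)|\le w(\delta|s|)$. Duhamel's formula and
$H_v\ge1$ give $\|\partial_v\cos(s\sqrt{H_v})\|\le|s|$. This proves all bounds in the operator
norm. For the $(k)$-norm, differentiate $f(H_v)=H_v^{-k}\tilde f(H_v)H_v^{-k}$, where
$\tilde f(\lambda)=\lambda^{2k}f(\lambda)$.
\end{proof}

\begin{lemma}\label{lm:heat}
For $j=1,2$, $|v|\le d$ and $y\ge0$,
\[
\|\chi_x\ph_\pm^j(H_v)\e^{\mp y(H_v-E_F)}\tL\|\le\e^{-3dy/4}w(|x_1|).
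\]
\end{lemma}

\begin{proof}
By the spectral theorem the left side is at most $\e^{-dy}$. It is also at most
$\e^{Cy}w(|x_1|)$. For the lower sign this is because
$\ph_-^j(\lambda)\e^{y(\lambda-E_F)}$ is $\e^{Cy}$ times a cutoff of scale one, uniformly in $y$.
For the upper sign it follows from Proposition \ref{prop:local} c) and the
Davies-Gaffney bound $\|\1_S\e^{-yH_v}\1_{S'}\|\le\e^{-r^2/4y}\le\e^{y-r}$. A weighted
geometric mean of the two estimates gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tr}]
The expectation of a product of two bounded nonnegative variables is at most a constant
times the smaller of their expectations. For a local factor $T'$ we apply this to
$\|\chi_xT'T\|\le\sum_y\|\chi_xT'\chi_y\|\|\chi_yT\|$. For a differential factor we apply
Proposition \ref{prop:local} a) to $T$ and $T^*$. If $\Lambda_j=c_0$ on the cell at $x$, then
$\chi_x[T,\Lambda_j]=\chi_xT(\Lambda_j-c_0)$. This proves a).

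In b), Proposition \ref{prop:local} a) shows that the expectation of the $x$-th term is at
most $C_N\langle x\rangle^{-N}$. The traces agree because
$\Tr T\chi_xT'=\Tr\chi_xT'T\chi_x$. For c), sum the trace norms of $TJ\chi_x$, respectively
$T\chi_x$, over $x$.
\end{proof}

To construct $\Pi$ we sort the localized states according to the side of the step on
which they lie. Time averages and localization centers are used in a similar way in the
bulk-edge correspondence \cite{EGS,BY}.

\begin{proof}[Proof of Proposition \ref{prop:static}]
Write $h=H_v$, $P_{\rm l}=\1(h\le E_F)$ and $P_{\rm r}=\1(h\le E_F+v)$. For a given site $x$
let $\tilde h=H+v\tL$ and $\widetilde P=\1(\tilde h\le E_F)$. Thus $\widetilde P=P_{\rm l}$ for
$x_1<0$ and $\widetilde P=P_{\rm r}$ otherwise. We first show that
\begin{equation}\label{eq:sides}
\E\|\chi_x(\widetilde P-P)\|\le w(|x_1|).
\end{equation}
We have $\widetilde P-P=(1-P)\widetilde P-P(1-\widetilde P)$. For $0<\eta\le d$ put
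$q=\1(H>E_F+\eta)$. Then
\[
q\widetilde P=-v\int_0^\infty\e^{-y(H-E_F)}q\,\tL\,\widetilde P\e^{y(\tilde h-E_F)}\,\di y .
\]
Split $q=\ph_+^2(H)+(q-\ph_+^2(H))$. Lemma \ref{lm:heat} applies to the first part, and the
second has spectral support in $I$. Hence $\|\chi_xq\widetilde P\|\le w(|x_1|)+\mu_x/\eta$. By
Proposition \ref{prop:loc} b), $\E\|\chi_x(1-P-q)\|\le C\eta^{1/2}$. The term
$P(1-\widetilde P)$ is treated in the same way, with $\1(H<E_F-\eta)$ and $\ph_-$. Optimizing
over $\eta$ and using \eqref{eq:mu}, we get \eqref{eq:sides}.

By Proposition \ref{prop:loc} a) and the RAGE theorem, the spectrum of $h$ in $I$ is
almost surely pure point. Let $P_I=\1_I(h)$, and let $P_\lambda$ be the eigenprojections.
Define
\[
M=\sum_{\lambda\in I}P_\lambda\Lambda_1P_\lambda,\qquad \Theta=\1(M>\tfrac12),\qquad
\Pi=P_{\rm l}(1-\Theta)+P_{\rm r}\Theta .
\]
Then $\Pi$ is a regular projection which commutes with $h$ and satisfies the identities
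in \eqref{eq:Pi}. It is local for the same reason as $P$.

The operator $M$ is the weak limit of the time averages of
$P_I\e^{\im sh}\Lambda_1\e^{-\im sh}P_I$. Also $\Theta\le2M$ and $P_I-\Theta\le2(P_I-M)$. Therefore
$\|\chi_x\Theta\|^2$ for $x_1<0$, and $\|\chi_x(P_I-\Theta)\|^2$ for $x_1\ge0$, are at most
$2\sup_s\|\chi_xP_I\e^{\im sh}\tL\|$. The expectation of this supremum is at most $w(|x_1|)$.
Since
\[
\Pi-P_{\rm l}=\Theta(P_{\rm r}-P_{\rm l}),\qquad
\Pi-P_{\rm r}=(P_I-\Theta)(P_{\rm l}-P_{\rm r}),
\]
the estimate in \eqref{eq:Pi} follows from \eqref{eq:sides}.

It remains to compute the current. Let $\theta\in C_c^\infty(\R)$ equal one near zero, and
put $\theta_R=\theta(x_1/R)$. For $q\in\{P,\Pi\}$ the operator $T_q=[q,[q,\Lambda_2]]$ is
$2$-confined, and $[\Lambda_2,q]=[T_q,q]$ because $q$ is a projection. We claim that
\[
\Tr q\,\theta_RJ=\im\Tr[\Lambda_2,q]\theta_Rh=\im\Tr T_q[q,\theta_Rh].
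\]
To see the first equality, insert a factor $\theta(x_2/R')$ in front of $\theta_R$. It then
follows from cyclicity, and we may let $R'\to\infty$ because $[\Lambda_2,q]$ is $2$-confined.
The second equality is cyclicity again, since $T_q\theta_Rh$ is trace class.

Now $[q,\theta_Rh]=[q,\theta_R]h+\theta_R[q,h]$, while $[\Pi,h]=0$ and $[P,h]=v[P,\Lambda_1]$.
Subtracting the formulas for $q=\Pi$ and $q=P$ gives
\begin{multline*}
\Tr(\Pi-P)\theta_RJ=\im\Tr h(T_\Pi-T_P)[\Pi,\theta_R]
+\im\Tr hT_P[\Pi-P,\theta_R]\\-\im v\Tr T_P\theta_R[P,\Lambda_1].
\end{multline*}
Let $R\to\infty$. The operator $h(T_\Pi-T_P)$ is confined in both directions, hence trace
class, and $[\Pi,\theta_R]\to0$ strongly. So the first term tends to zero. The second term
tends to zero by Proposition \ref{prop:tr} b) and dominated convergence, because $\Pi-P$ is
$1$-confined. The remaining terms converge in the same way, and we obtain
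\[
\Tr(\Pi-P)J=-\im v\Tr[P,[P,\Lambda_2]][P,\Lambda_1]
=\im v\Tr P\bigl[[P,\Lambda_1],[P,\Lambda_2]\bigr]=\sigma v.\qedhere
\]
\end{proof}

\section{Propagation estimates}\label{sec:prop}

Let $U(t,s)$ be the propagator of \eqref{eq:Ht} and $U=U(t,0)$. Since $\Lambda_1$ is bounded on
every $\Hi^k$, the Dyson series shows that $U(t,s)$ preserves these spaces. The same is
true for complex voltages. This justifies the differentiations below.

Continuation to complex time is a classical tool in adiabatic theory with a gap, see for
example \cite{JKP}. We use an almost analytic version, in which the smallness of the total
variation of $v$ takes the place of the gap.

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Fix $x$ and $N\ge1$. For real $y$ put
\[
v_y(s)=\sum_{k=0}^Nv^{(k)}(s)\frac{(\im y)^k}{k!}.
\]
Then $v_y(0)=0$ and $\partial_yv_y=\im\dot v_y-\im v^{(N+1)}(\im y)^N/N!$. If $|y|\le c_N/\eps$ with
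$c_N$ small enough, then for $0\le s\le1/\eps$
\begin{equation}\label{eq:vy}
|v_y(s)-v(s)|\le|\beta|\eps|y|\bigl(1+|g'(\eps s)|\bigr).
\end{equation}
Let $W_y(s,s')$ be the propagator of $H+v_y(s)\tL$, and $W_y=W_y(t,0)$. Its norm is at most
$\exp\int_{s'}^s|\operatorname{Im}v_y|$. By \eqref{eq:beta0} and \eqref{eq:vy},
\[
\|W_y(t,s)\|\,\|W_y(s,0)\|\le\e^{d|y|/4}\qquad(0\le s\le t).
\]
Duhamel's formula, and differentiation of $W_y(t,s)(H+v_y(s)\tL)W_y(s,0)$ in $s$, give
respectively
\begin{align*}
\partial_yW_y&=-\im\int_0^t\partial_yv_y(s)\,W_y(t,s)\tL W_y(s,0)\,\di s,\\
(H+v_y(t)\tL)W_y-W_yH&=\int_0^t\dot v_y(s)\,W_y(t,s)\tL W_y(s,0)\,\di s .
\end{align*}
With $\tilde h=H+v(t)\tL$ we conclude that
\[
\partial_yW_y=\tilde hW_y-W_yH+(v_y(t)-v(t))\tL W_y+R_y,\qquad
\|R_y\|\le C_N\eps^N|y|^N\e^{d|y|/4}.
\]
For $y\ge0$ consider
\[
T(y)=\chi_x\ph_+^j(h)\e^{-y(\tilde h-E_F)}W_y\,\e^{y(H-E_F)}P .
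\]
Then $\|T(0)\|=\|\chi_x\ph_+^j(h)\varrho\|$. The operators $\tilde h$ and $h$ differ by a constant
of modulus at most $d/4$, so $\|T(y)\|\le\e^{-dy/2}$. In $T'(y)$ the terms
$\tilde hW_y-W_yH$ cancel. By \eqref{eq:vy} and Lemma \ref{lm:heat},
\[
\|T'(y)\|\le|\beta|\eps\,y\,\e^{-dy/4}w(|x_1|)+C_N\eps^Ny^N\e^{-dy/2},
\]
with $w$ independent of $N$. Integration over $0\le y\le c_N/\eps$ proves the first bound.
For the second, replace $\ph_+$ by $\ph_-$ and $P$ by $1-P$, and take $y\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:X}]
a) For a solution $\psi(t)$ of the Schr\"odinger equation,
\[
\Bigl|\frac{\di}{\di t}\|H(t)^k\psi\|\Bigr|\le\|(\partial_tH(t)^k)\psi\|
\le C_k|\dot v|\,\|H(t)^k\psi\| .
\]
By Gronwall's inequality, interpolation and duality, $U(t,s)$ is uniformly bounded on each
$\Hi^k$, $k\in\Z$, as in \cite[Lemma 5.1]{ES}. Hence $\varrho$ is regular. In the scaled time
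$s=\eps t$ we have
\[
\frac X\beta=-\frac\im\eps\int_0^sg(s')\,U_\eps(s,s')[\Lambda_1,P]U_\eps(s',s)\,\di s',
\]
where $U_\eps$ is generated by $\eps^{-1}(H+\beta g(s)\Lambda_1)$. Since $[\Lambda_1,P]$ is regular,
this gives the bound on $\|X\|_{(k)}$ and, by Duhamel's formula, the bounds on the
derivatives.

Let $\widetilde U$ be the propagator from $0$ to $t$ with $\tL$ in place of $\Lambda_1$. Then
$X=[\widetilde U,P]\widetilde U^*$. In both terms of the commutator we compare $\widetilde U$ with
$\e^{-\im tH}$, which commutes with $P$. For every bounded Borel function $f$ this gives
\begin{equation}\label{eq:duh}
\|\chi_xf(H)X\|\le\frac{C|\beta|}{\eps}\sup_{|s|\le1/\eps}
\Bigl(\|\chi_xf(H)\e^{-\im sH}\tL\|+\|\chi_xf(H)P\e^{-\im sH}\tL\|\Bigr).
\end{equation}
Take $f(\lambda)=f_0(\lambda/R)$ with $R=\xo$, where $f_0\in C_c^\infty$ equals one on
$[0,|E_F|+1]$. Then $f(H)P=\ph_-^2(H)+(P-\ph_-^2(H))$, and the last part contributes at most
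$\mu_x$ to the supremum. For $G(a)=f(a^2)\e^{-\im sa^2}$ and $G(a)=\ph_-^2(a^2)\e^{-\im sa^2}$ we
have $\|G^{(n+1)}\|_{L^1}\le C_nR^{1+n/2}\eps^{-n-1}$. So Proposition \ref{prop:local} b), with
$n=2N+2$, bounds the other contributions by $C_N\eps^{-2N-3}R^{-N}$. Finally
$\|(1-f(H))X\|\le C_NR^{-N}\|H^NX\|\le C_NR^{-N}|\beta|/\eps$. This proves \eqref{eq:apriori}.

\smallskip
b) By \eqref{eq:Pi},
\[
Y=\ph_+^2(h)\varrho-\ph_-^2(h)(1-\varrho)+\ph_0^2(h)(P-\Pi)+\ph_0^2(h)X .
\]
We multiply by $\chi_x$ on the left. The first two terms are controlled by Proposition
\ref{prop:energy}, and the third by \eqref{eq:Pi} and Proposition \ref{prop:local} c). In the
last term, Proposition \ref{prop:local} c) allows us to replace $\ph_0^2(h)$ by
$\ph_0^2(H+c_0v)$, with $c_0\in\{0,1\}$, at the cost of $w(|x_1|)$. As a function of $H$ this is
supported in $I$, so \eqref{eq:duh} gives the bound $C\mu_x/\eps$. Altogether
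\[
\E\bigl(\|\chi_xY\|+\|\chi_xX\|\bigr)\le\eps^{-1}w(|x_1|)+C_N\eps^N,
\]
with $w$ independent of $N$. If $p_0$ is large, the right side is at most $C_N\eps^N$ for
$|x_1|\ge\log^{p_0}(\e/\eps)$ and all $N$. By \eqref{eq:apriori} and \eqref{eq:Pi}, the left side
is also at most $C_{N'}\eps^{-2N'-4}\xo^{-N'}$ for all $N'$. The geometric mean of the two bounds,
with $N$ large compared to $N'$, proves b).

\smallskip
c) Let $U_1(t,s)=H(t)U(t,s)-U(t,s)H(s)$ and $U_1=U_1(t,0)$. Then
\[
U_1(t,s)=\int_s^t\dot v(s')\,U(t,s')\Lambda_1U(s',s)\,\di s',
\]
so $\|U_1(t,s)\|\le C|\beta|$ and $\|[H,U]\|\le C|\beta|$. Next,
\begin{multline*}
hU_1-U_1H=\int_0^t\dot v(s)\Bigl(U_1(t,s)\Lambda_1U(s,0)+U(t,s)\Lambda_1U_1(s,0)\\
-\im\,\partial_s\bigl(U(t,s)\Lambda_1U(s,0)\bigr)\Bigr)\di s .
\end{multline*}
Integrating the last term by parts, we find $\|[H,U_1]\|\le C|\beta|(|\beta|+\eps)$.

Let $q$ be a spectral projection of $H$ for a subset of $[E_F+\eta,\infty)$. For $T=U$ or
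$T=U_1$,
\[
qTP=\int_0^\infty\e^{-y(H-E_F)}q\,[H,T]\,P\e^{y(H-E_F)}\,\di y,
\]
and so $\|qTP\|\le\|[H,T]\|/\eta$. Since $qX=qUPU^*$ and $\im\dot\varrho=U_1PU^*-UPU_1^*$, we get
\begin{equation}\label{eq:eta}
\|qX\|\le C|\beta|/\eta,\qquad\|q\dot\varrho\|\le C|\beta|(|\beta|+\eps)/\eta .
\end{equation}
The same holds for subsets of $(-\infty,E_F-\eta]$, by exchanging $P$ and $1-P$. For
$\eta=2^{-\nu}$ the bounds \eqref{eq:eta} hold even with $q=1$, because $\|X\|\le C|\beta|/\eps$ and
$\|\dot\varrho\|\le C|\beta|$. Now split the energy axis into the sets $|\lambda-E_F|>1$,
$2^{-j-1}<|\lambda-E_F|\le2^{-j}$ for $0\le j<\nu$, and $|\lambda-E_F|\le2^{-\nu}$. Insert the
corresponding projections of $H$ after $\chi_x$, and apply \eqref{eq:eta} to each term.
\end{proof}

\section{Localization estimates}\label{sec:loc}

It remains to prove Proposition \ref{prop:loc}. The methods of this section are known.
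We use Stollmann's form of the Wegner estimate \cite{St} together with unique
continuation (compare \cite{CHK}), a fixed energy multiscale analysis \cite{FS,GK1}, and
the principle that slow transport provides the initial scale \cite{GK2}. For non-ergodic
operators see \cite{RM}. We give the proofs because we need uniformity in $v$.

For an integer $L$, let $Q_L(x)$ be the open square formed by the cells $y$ with
$|y-x|\le L$. Let $H_v^Q$ be the Dirichlet restriction of $H_v$ to such a square $Q$. By the
diamagnetic inequality it has at most $CL^2$ eigenvalues below $E_F+2$.

\begin{lemma}[Wegner estimate]\label{lm:wegner}
For $Q=Q_L(x)$, $|v|\le1$, $E\le E_F+1$ and $\eta>0$,
\[
\Prob\bigl(\dist(E,\spec H_v^Q)\le\eta\bigr)\le CL^4\eta .
\]
\end{lemma}

\begin{proof}
After relabelling the $\omega_j$, we may assume $u\ge c$ on a disc $\mathcal D$ inside the cell
at the origin. Let the $\omega_j$ range over a bounded interval, and let $\psi$ be an
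eigenfunction of $H_v^Q$ with eigenvalue at most $E_F+2$, extended by zero. We claim that
for each cell $y$ in $Q$
\begin{equation}\label{eq:ucp}
\|\chi_y\psi\|^2\le C\|\1_{y+\mathcal D}\psi\|^2+\tfrac1{18}\|\chi_y^+\psi\|^2 .
\end{equation}
Otherwise there is a sequence of examples with $\|\chi_y\psi\|=1$, $\|\chi_y^+\psi\|^2\le18$ and
$\|\1_{y+\mathcal D}\psi\|\to0$. Move $y$ to the origin by a magnetic translation. Along a
subsequence, the rectangle in which $Q$ meets the block is fixed, the eigenvalues converge,
and the potentials converge uniformly on it. By Caccioppoli's inequality and Rellich's
theorem, we may also assume that $\psi$ converges weakly on the rectangle and in norm on the
cell. The limit is a nonzero solution of a magnetic Schr\"odinger equation which vanishes
on $\mathcal D$. This contradicts unique continuation.

Summing \eqref{eq:ucp} over $y$ gives $\int\sum_ju(\cdot-j)|\psi|^2\ge c\|\psi\|^2$. The $n$-th
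eigenvalue $E_n(\omega)$ is nondecreasing in each $\omega_j$. Let $\omega-s$ denote the shift of all
the $\omega_j$ by $-s$. By the Hellmann-Feynman formula, $E_n(\omega-s)\le E_n(\omega)-cs$ for
$0\le s\le1$, provided $E_n(\omega)\le E_F+2$. We may assume that $\eta$ is small, and we take
$s=3\eta/c$. Then
\[
\Prob(|E_n-E|\le\eta)\le\Prob\bigl(E_n(\omega-s)<E-\eta\bigr)-\Prob\bigl(E_n(\omega)<E-\eta\bigr).
\]
Shifting one variable by $s$ changes the probability of a monotone event by at most $Cs$.
There are $O(L^2)$ relevant variables and $O(L^2)$ relevant values of $n$.
\end{proof}

Given $E$ and $v$, call a site $x$ \emph{$(L,\kappa)$-good} if every $\psi\in L^2(Q_L(x))$ which
solves $(H_v-E)\psi=0$ in $Q_L(x)$ satisfies
\[
\|\chi_x\psi\|\le\kappa\max_{|y-x|\le L}\|\chi_y\psi\| .
\]
This property persists if $L$ or $\kappa$ is increased. For large $L$, the events for two sites
at distance more than $3L$ are independent.

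For each square we choose a smooth function $\theta$, compactly supported in the square and
equal to one except in its outer layer of cells. We let $\nabla\theta$ be supported in the middle
of that layer. If $\psi$ solves the equation in the layer, Caccioppoli's inequality bounds
$\|[H,\theta]\psi\|$ by a constant times the norm of $\psi$ on the layer.

\begin{lemma}[Multiscale analysis]\label{lm:msa}
There are $d\in(0,\frac14]$ and $\zeta>0$ with the following property. Let
$\gamma_L=\e^{-L^\zeta}$. For all large $L$, all $x$, $E\in I$ and $|v|\le d$, the site $x$ is
$(L,\gamma_L^8)$-good with probability at least $1-\gamma_L^8$.
\end{lemma}

\begin{proof}
Let $\mathrm S(L,\kappa)$ be the statement that, for all $E\in I$ and $|v|\le d$, each site is
$(L,\kappa)$-good with probability at least $1-\kappa^{1/6}$.

We first prove $\mathrm S(L,L^{-80})$ for a large $L=L_0$, with $d=L_0^{-103}$. Put $Q=Q_L(x)$,
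$z=E_F+\im d$, $R=(H-z)^{-1}$, and $\alpha=\|\chi_xR\,(1-\1_{Q_{L-1}(x)})\|$. We apply \eqref{eq:DL}
to $RF(H)=\im\int_0^\infty\e^{-\im s(H-z)}F(H)\,\di s$, and Proposition \ref{prop:local} b) to
$R(1-F(H))$. This gives $\E\,\alpha\le C_Nd^{-1}L^{-N}$. By Lemma \ref{lm:wegner}, outside an event of
probability $CL^{-16}$ we therefore have
\[
\alpha\le d,\qquad\dist(E_F,\spec H^Q)\ge L^{-20}.
\]
For $\phi=R^*\chi_xf$ we have $(H^Q-\bar z)\theta\phi=\chi_xf+[H,\theta]\phi$. Hence
$\|\chi_xR\|\le\alpha+L^{20}(1+C\alpha)\le CL^{20}$. If $\psi$ solves $(H_v-E)\psi=0$ in $Q$, then
\[
\chi_x\psi=\chi_xR\bigl([H,\theta]\psi+(E-z-v\Lambda_1)\theta\psi\bigr).
\]
It follows that
$\|\chi_x\psi\|\le C(\alpha+dL^{20})\|\psi\|\le CL^{-82}\max_y\|\chi_y\psi\|$. This proves
$\mathrm S(L_0,L_0^{-80})$ for large $L_0$.

Next we show that $\mathrm S(L,\kappa)$ implies $\mathrm S(15L,\kappa^{3/2})$ if $L\ge L_0$ and
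$\kappa\le L^{-80}$. Outside an event of probability $CL^6\kappa^{1/3}\le\kappa^{1/4}$, the following two
statements hold for the sites of $Q_{15L}(x)$:
\begin{itemize}
\item of any two sites at distance more than $3L$, at least one is $(L,\kappa)$-good;
\item $\dist(E,\spec H_v^{Q_{4L}(y)})\ge\kappa^{1/3}$ for every site $y$.
\end{itemize}
Let $\psi$ be a solution in $Q_{15L}(x)$, and let $|y-x|\le10L$. If $y$ is not good, then all
sites in the outer layer of $Q_{4L}(y)$ are good. Writing
$\theta\psi=(H_v^{Q_{4L}(y)}-E)^{-1}[H,\theta]\psi$, we obtain
\[
\|\chi_y\psi\|\le CL\kappa^{2/3}\max_{|y'-y|\le5L}\|\chi_{y'}\psi\|
\le\kappa^{1/2}\max_{|y'-y|\le5L}\|\chi_{y'}\psi\| .
\]
The last bound is trivially true if $y$ is good. Applying it three times shows that $x$ is
$(15L,\kappa^{3/2})$-good.

Since $\kappa^{3/2}\le(15L)^{-80}$, the step can be iterated. We get
$\mathrm S(15^kL_0,L_0^{-80(3/2)^k})$ for all $k$. By monotonicity in $L$, the lemma holds for any
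$\zeta<\log(3/2)/\log15$.
\end{proof}

\begin{lemma}\label{lm:res}
Let $\mathcal G_L(x,v)=\{E\in I:\dist(E,\spec H_v^{Q_L(x)})\ge\gamma_L\}$. For $|v|\le d$ and large $L$,
\[
\E\|\chi_x\1_{\mathcal G_L(x,v)}(H_v)\|\le C\gamma_L .
\]
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_L$, $Q=Q_L(x)$ and $\mathcal G=\mathcal G_L(x,v)$. Divide $I$ into $O(\gamma^{-4})$ intervals
$\Delta_j$ of length at most $\gamma^4$, with midpoints $E_j$. Outside an event of probability
$C\gamma^4$, the site $x$ is $(L,\gamma^8)$-good at every $E_j$. Suppose that $\Delta_j$ meets $\mathcal G$, so
that $\dist(E_j,\spec H_v^Q)\ge\gamma/2$. Let $\psi$ be a unit vector in the range of
$\1_{\Delta_j}(H_v)$. Then
\[
\psi_1=(H_v^Q-E_j)^{-1}\1_Q(H_v-E_j)\psi
\]
has norm at most $\gamma^3$, and $\psi-\psi_1$ solves the equation in $Q$ at the energy $E_j$. Hence
$\|\chi_x\psi\|\le C\gamma^3$. Summing over these $j$, we get
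$\|\chi_x\1_{\mathcal G}(H_v)\|^2\le\sum_j\|\chi_x\1_{\Delta_j}(H_v)\|^2\le C\gamma^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
It suffices to consider large $|x-y|$ in a), small $\eta$ in b), and large $L$ in c).

a) Let $L=\lfloor|x-y|/4\rfloor$. The operators $H_v^{Q_L(x)}$ and $H_v^{Q_L(y)}$ are independent.
Condition on the first, and apply Lemma \ref{lm:wegner} at each of its $O(L^2)$ eigenvalues
near $I$. This shows that $\mathcal G_L(x,v)\cup\mathcal G_L(y,v)=I$ outside an event of probability
$CL^6\gamma_L$. In that case, since $T$ commutes with $H_v$,
\[
\|\chi_xT\chi_y\|\le\|\chi_x\1_{\mathcal G_L(x,v)}(H_v)\|+\|\1_{\mathcal G_L(y,v)}(H_v)\chi_y\|
\]
for all admissible $T$. Now use Lemma \ref{lm:res}.

b) Take the smallest $L$ with $\gamma_L\le\eta$, so that $L\le C\log^{1/\zeta}(1/\eta)$. Outside an event
of probability $CL^4\eta$ we have $[E_F-\eta,E_F+\eta]\subset\mathcal G_L(x,0)$, and Lemma \ref{lm:res}
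applies.

c) Call $n$ nonresonant if $\dist(E,\spec H_{v_0}^{Q_L(x)})\ge3\delta$ for all $x\in S_n$. For large
$L$ these events are independent for $n=1,\dots,L$. Each of them fails with probability at most
$CL^5\delta\le\frac12$. Let $n$ be the first nonresonant index, and $n=1$ if there is none. If $n$ is
nonresonant and $|v-v_0|\le\delta$, then $I\cap[E-\delta,E+\delta]\subset\mathcal G_L(x,v)$ for all $x\in S_n$,
because $\delta\ge\gamma_L$. We apply Lemma \ref{lm:res} to the $O(L^2)$ sites of $S_1\cup\dots\cup S_L$.
The expectation in c) is then at most $2^{-L}+CL^2\gamma_L$.
\end{proof}

\end{document}
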